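\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\usepackage[a4paper,text={160mm,230mm},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\w}{\omega}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\mumin}{\mu_{\min}}
\DeclareMathOperator{\rc}{Ric}
\DeclareMathOperator{\hsc}{H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Psef}{Psef}
\DeclareMathOperator{\Hom}{Hom}
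\DeclareMathOperator{\Spec}{Spec}

\title[Areas of rational curves]{Sharp area bounds for rational curves on compact K\"ahler manifolds with positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp quantitative form of the rational connectedness of positively curved K\"ahler manifolds. Suppose that the holomorphic sectional curvature, or the Ricci curvature, of a compact K\"ahler $n$-fold is at least that of $\PP^n$, whose lines have area $2\pi$. Then any $k$ points lie on a connected union of rational curves of area at most $2\pi kn/(n+1)$, and their positions on the domain $\PP^1$ may be prescribed. The constant is optimal for both curvatures, and for the holomorphic sectional curvature equality characterizes $\PP^n$. In particular, any two points are joined by a rational chain of area less than $4\pi$, in every dimension. As an application, any two points of a K\"ahler-Einstein Fano variety are joined by a rational chain of anticanonical degree at most $2n$, which is again optimal.
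\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements}

This paper asks how large the rational curves on a compact K\"ahler manifold have to be when the curvature has a positive lower bound. We first state the answer for the two classical curvatures, and then the more general results behind it. All manifolds are connected. The Fubini-Study form $\ddb\log(1+|z|^2)$ serves as the model: it has holomorphic sectional curvature $\hsc\equiv2$ and Ricci form $\rc=(n+1)\w$, and its lines have area $2\pi$.

\subsection{Rational curves of small area}
A compact K\"ahler manifold with $\rc>0$ is rationally connected, by Campana \cite{Cam92} and Koll\'ar-Miyaoka-Mori \cite{KMM}. Yau's conjecture that the same holds when $\hsc>0$ (cf. \cite[Problem 47]{Yau}) was proved by Heier-Wong \cite{HW} for projective manifolds and by Yang \cite{Yang} in general. Weaker sufficient conditions were found in \cite{Ni,LZZ,ZZ}.

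A lower curvature bound also controls size. It bounds the diameter, by the theorems of Myers and Tsukamoto \cite{Tsu}, and Datar-Seshadri \cite{DS} recently obtained the volume comparison under $\hsc\geq2$. The corresponding question for rational curves, which we formulate as follows, is the effective version of Yau's conjecture and of the theorem of Campana and Koll\'ar-Miyaoka-Mori.

\begin{problem}\label{problem}
Let $(X,\w)$ be a compact K\"ahler manifold with $\hsc\geq2$ or $\rc\geq(n+1)\w$. Can given points of $X$ be joined by rational curves whose total area is bounded in terms of the curvature bound alone? What is the best bound?
\end{problem}

\noindent For the Ricci curvature, the Fano theory joins two points by at most $2^n-1$ rational curves of anticanonical degree at most $n+1$, and by at most $n$ such curves if the Picard number is one (see \cite[Chapter V]{Kol}). This gives the area bounds $2\pi(2^n-1)$ and $2\pi n$. For the holomorphic sectional curvature we know of no earlier bound at all. Here $-K_X$ need not be nef and there are infinitely many deformation types, since all Hirzebruch surfaces occur \cite{Hit}. Moreover, the proofs quoted above derive a contradiction from the MRC fibration and do not keep track of any curve.

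We solve Problem \ref{problem} for any number of points, with their parameters on $\PP^1$ prescribed.

\begin{definition}\label{defn-interpolating}
Let $k\geq2$. A {\em $k$-point datum} on $X$ consists of distinct points $a_1,\dots,a_k\in\PP^1$ and arbitrary points $x_1,\dots,x_k\in X$. An {\em interpolating curve} for it is a connected curve $\Gamma\subset\PP^1\times X$ which contains every $(a_i,x_i)$ and is the union of the graph of a morphism $\PP^1\to X$ with finitely many rational curves lying in fibres $\{b\}\times X$. Its area and its degree are computed by pulling back from $X$.
\end{definition}

\noindent In other words, $\Gamma$ is a map $\PP^1\to X$ with $a_i\mapsto x_i$, with bubbles allowed. These are the curves that enter the virtual Tevelev degrees of \cite{BP}. The first main result is

\begin{theorem}\label{main-area}
Let $(X,\w)$ be a compact K\"ahler manifold of dimension $n$ with $\hsc\geq2$ or $\rc\geq(n+1)\w$. Then every $k$-point datum on $X$ has an interpolating curve $\Gamma$ with
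\begin{equation}\label{equa-main}
\int_\Gamma\w\leq\frac{2\pi kn}{n+1}.
\end{equation}
\end{theorem}

\noindent Taking $k=2$, we get a Myers type theorem in which rational chains replace geodesics.

\begin{corollary}\label{coro-two}
Under either assumption, any two points of $X$ are joined by a chain of rational curves of total area at most $4\pi n/(n+1)<4\pi$.
\end{corollary}

The constant in \eqref{equa-main} is the best possible under each of the two assumptions. We say that {\em equality is attained for $k$} if some $k$-point datum has no interpolating curve of area less than $2\pi kn/(n+1)$.

\begin{theorem}\label{main-sharp}
The following hold in every dimension $n$.
\begin{itemize}
\item[(1)] On $\PP^n$ with the Fubini-Study metric, equality is attained for every multiple $k$ of $n+1$.
\item[(2)] On $(\PP^1)^n$ with the product metric satisfying $\rc=(n+1)\w$, equality is attained for every even $k$.
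\item[(3)] If $\hsc\geq2$ and equality is attained for some $k$, then $(X,\w)$ is holomorphically isometric to $\PP^n$ with the Fubini-Study metric.
\end{itemize}
\end{theorem}

\noindent By (2), Corollary \ref{coro-two} is optimal for the Ricci curvature. For the holomorphic sectional curvature and the single value $k=2$, we only determine the best constant up to a factor less than two: it lies between $2\pi$ and $4\pi n/(n+1)$. We also make no claim that the curves can be chosen irreducible.

\subsection{Weighted BC curvature and Fano varieties}
Ni \cite{Ni} calls a Hermitian bundle {\em BC-$p$ positive} if, for each $p$-plane in a fibre, the trace of the curvature over that plane is positive in at least one tangent direction. We need a version with weights and with an explicit constant.

\begin{definition}\label{defn-weighted}
Let $(X,\w)$ be a K\"ahler manifold and $h$ any Hermitian metric on $T_X$, with Chern curvature $R^h$. We say that $h$ has {\em weighted BC curvature at least $\kappa$} if for every $x\in X$, every $h$-unitary basis $e_1,\dots,e_n$ of $T_{X,x}$ and all $\lambda_1,\dots,\lambda_n\geq0$ with $\sum\lambda_j=1$, there is $v\in T_{X,x}$ such that
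$$|v|_\w=1,\qquad\sum_{j=1}^n\lambda_jR^h(v,\bar v,e_j,\bar e_j)\geq\kappa.$$
\end{definition}

\noindent This condition is a quantitative form of the mean curvature positivity of \cite{LZZ}, and is closely related to the averaged RC-positivity used in \cite{DS}. Both assumptions of Theorem \ref{main-area} imply it with $\kappa=(n+1)/n$. Hence Theorem \ref{main-area} is a special case of

\begin{theorem}\label{main-weighted}
Let $(X,\w)$ be a compact K\"ahler manifold such that $T_X$ has a Hermitian metric of weighted BC curvature at least $\kappa>0$. Then every $k$-point datum on $X$ has an interpolating curve of area at most $2\pi k/\kappa$.
\end{theorem}

The second main result is algebraic, and allows singularities. We write $\mumin$ for the least slope of a quotient.

\begin{theorem}\label{main-break}
Let $X$ be an irreducible complex projective variety, $H$ an ample divisor, and $f:C\to X_{\mathrm{reg}}$ a morphism from a smooth projective curve with $\mumin(f^*T_X)>0$. Then every $k$-point datum on $X$ has an interpolating curve $\Gamma$ with
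$$H\cdot\Gamma\leq k\,\frac{\deg f^*H}{\mumin(f^*T_X)}.$$
\end{theorem}

\noindent Rational chain connectedness under this hypothesis is known from Bogomolov-McQuillan \cite{BM}, who also point out that the degrees can be bounded effectively; see also \cite{KST}. What is new is the optimal constant, together with the control of the $a_i$. For a curve through one point, the analogous estimate is due to Miyaoka-Mori \cite{MM}, and its optimal form to Jovanovic-Lehmann-Riedl \cite{JLR}.

\begin{corollary}\label{coro-Fano}
Let $X$ be a normal complex projective variety of dimension $n$ such that $-K_X$ is $\mathbb Q$-Cartier and ample.
\begin{itemize}
\item[(1)] If $T_X$ is slope semistable with respect to $-K_X$, then every $k$-point datum has an interpolating curve with $-K_X\cdot\Gamma\leq kn$.
\item[(2)] If $X$ is smooth and $\mathrm{Pic}(X)$ is generated by an ample divisor $H$, then every $k$-point datum has an interpolating curve with $H\cdot\Gamma\leq kn$.
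\end{itemize}
\end{corollary}

\noindent Part (1) applies to all K\"ahler-Einstein $\mathbb Q$-Fano varieties, since their tangent sheaves are polystable \cite{DGP}. For $k=2$ it gives the bound $2n$, which $(\PP^1)^n$ attains. Part (2) improves the classical anticanonical bound $n(n+1)$ for two points whenever the index is less than $(n+1)/2$.

\vspace{0.1cm}

We now describe the method. Its starting point is the {\em Hermitian ratio} of S. Zhang and X. Zhang \cite{ZZ}. They compare a pseudo-effective weight on the canonical bundle of the MRC base with the norm of a decomposable form. At a maximum of the ratio, positivity of the curvature in one direction gives a contradiction. We apply this idea to a weighted product of decomposable forms, coming from arbitrary quotients of $T_X$, and we allow the weight to be negative by a definite multiple of $\w$ (Proposition \ref{prop-ratio}). Thus a whole convex set of classes misses the pseudo-effective cone. A separating hyperplane then leads to a curve along which all slopes of $T_X$ are large (Proposition \ref{prop-curve}); this step borrows from Lehmann-Xiao \cite{LX} the idea of maximizing the volume on a slice.

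It remains to break that curve. Following Mori \cite{Mori} and Miyaoka-Mori, we use the Frobenius map to gain room for many marked points. We let them collide in groups of $k$, so that each group produces its own interpolating curve, and we keep the cheapest one. Colliding marked points in order to force bubbles is also the mechanism of \cite{JLR}. The argument uses neither the MRC fibration nor the Graber-Harris-Starr theorem.

\vspace{0.1cm}

{\em Plan of the paper.} Section \ref{section-basic} contains the curvature computations and the results we quote. In Section \ref{section-slopes} we pass from curvature to slopes along a curve. Section \ref{section-interpolation} produces the interpolating curves and proves the statements above.

\section{Basic materials}\label{section-basic}

\subsection*{Notations and Conventions}
For a real $(1,1)$-form $\alpha=\sqrt{-1}\alpha_{i\bar j}dz^i\wedge d\bar z^j$ we put $\alpha(v,\bar v)=\alpha_{i\bar j}v^i\bar v^j$. Curvature forms of line bundles represent $2\pi c_1$. We regard $R^h(v,\bar v)$ as an $h$-self-adjoint endomorphism of $T_{X,x}$. Then Definition \ref{defn-weighted} says that for each $h$-self-adjoint $\Lambda\geq0$ of trace one there is an $\w$-unit vector $v$ with $\tr(\Lambda R^h(v,\bar v))\geq\kappa$.

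For a projective manifold $X$, let $N^1(X)$ be the real N\'eron-Severi space and $\Psef(X)$ its pseudo-effective cone. Each class in this cone contains a closed positive current. Quotient sheaves are always nonzero and torsion-free.

\subsection{Weighted BC curvature}
We shall use the standard inequality
\begin{equation}\label{equa-Bochner}
\big(\ddb\log|s|^2\big)(v,\bar v)\geq-\frac{\langle R^E(v,\bar v)s,s\rangle}{|s|^2},
\end{equation}
valid for a holomorphic section $s$ of a Hermitian bundle $E$ wherever $s\neq0$.

The first part of the next lemma is a weighted form of Berger's averaging; compare \cite{DS}. The conformal change in the second part is in the spirit of the treatment of conformally K\"ahler metrics in \cite{ZZ}.

\begin{lemma}\label{lem-curvature}
Let $(X,\w)$ be a compact K\"ahler manifold of dimension $n$, with metric $g$.
\begin{itemize}
\item[(1)] If $\hsc\geq2$ or $\rc\geq(n+1)\w$, then $g$ has weighted BC curvature at least $(n+1)/n$.
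\item[(2)] If $\hsc\geq2$ and $\hsc\not\equiv2$, then some conformal multiple of $g$ has weighted BC curvature at least $\kappa$, for some $\kappa>(n+1)/n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda$ have unitary eigenbasis $e_j$ and eigenvalues $\lambda_j\geq0$ with sum one. If $\rc\geq(n+1)\w$, then $\sum_i\sum_j\lambda_jR_{i\bar ij\bar j}\geq n+1$, so one of the vectors $v=e_i$ works.

Suppose that $\hsc\geq2$. Put $\xi=\sum\sqrt{\lambda_j}\,\xi_je_j$, where the $\xi_j$ are independent standard complex Gaussian variables. The K\"ahler symmetries give
\begin{equation}\label{equa-Gauss}
F(x,\Lambda):=\sum_{i,j}\lambda_i\lambda_jR_{i\bar ij\bar j}-1-\tr\Lambda^2
=\frac12\,\mathbb E\big[R(\xi,\bar\xi,\xi,\bar\xi)-2|\xi|^4\big]\geq0.
\end{equation}
Since $\tr\Lambda^2\geq1/n$ and $\sum\lambda_i=1$, some $i$ satisfies $\sum_j\lambda_jR_{i\bar ij\bar j}\geq1+1/n$. This proves (1).

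For (2), note that $F$ is smooth in $x$ and polynomial in $\Lambda$. By \eqref{equa-Gauss}, the function $s(x)=F(x,I/n)\geq0$ vanishes only where $\hsc\equiv2$. So its mean value $\bar s$ is positive. Solve $\frac1n\sum_iu_{i\bar i}=s-\bar s$ on $X$, and put $h=e^{\varepsilon u}g$ with $0<\varepsilon\leq1$. Then $R^h(v,\bar v)=R(v,\bar v)-\varepsilon u_{v\bar v}I$.

Write $\delta^2=\tr(\Lambda-I/n)^2=\tr\Lambda^2-1/n$. For a constant $B$ independent of $x$, $\Lambda$ and $\varepsilon$, we have
$$F\geq\varepsilon F\geq\varepsilon(s-B\delta),\qquad\sum_i\lambda_iu_{i\bar i}\leq s-\bar s+B\delta.$$
Therefore
$$\sum_i\lambda_i\tr\big(\Lambda R^h(e_i,\bar e_i)\big)\geq1+\frac1n+\delta^2-2B\varepsilon\delta+\varepsilon\bar s\geq1+\frac1n+\varepsilon\bar s-B^2\varepsilon^2.$$
For small $\varepsilon$ the last number exceeds $1+1/n$, and again one of the $e_i$ works.
\end{proof}

The following is a case of Ni's vanishing theorem \cite{Ni}. We recall the short proof.

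\begin{lemma}\label{lem-projective}
Under the assumptions of Theorem \ref{main-weighted}, $X$ is projective and $H^{1,1}(X,\R)=N^1(X)$.
\end{lemma}

\begin{proof}
By the theorems of Kodaira and Lefschetz, it is enough to exclude a nonzero holomorphic $2$-form $\sigma$. At a maximum point of $|\sigma|_h$, choose a unitary coframe in which $\sigma=\sum c_je^{2j-1}\wedge e^{2j}$. Put $\lambda_{2j-1}=\lambda_{2j}=|c_j|^2/(2\sum_l|c_l|^2)$, and let any remaining weight be zero. The right-hand side of \eqref{equa-Bochner} for $\sigma$ equals $2\sum\lambda_jR^h(v,\bar v,e_j,\bar e_j)$. This is positive for some $v$, which is impossible at a maximum.
\end{proof}

\subsection{Volumes and slopes}
The volume function on $N^1(X)$ is continuous, is positive exactly on the big cone, and equals $D^n$ for nef $D$. It does not decrease when a pseudo-effective class is added, or under push-forward by a birational morphism. We need three further facts.

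\begin{lemma}\label{lem-volume}
Let $X$ be a complex projective manifold of dimension $n$.
\begin{itemize}
\item[(1)] {\rm(Boucksom-Favre-Jonsson \cite{BFJ})} The function $\vol$ is $C^1$ on the big cone.
\item[(2)] {\rm(Siu's inequality, \cite[Section 2.2]{Laz})} If $A$ and $N$ are nef, then $\vol(A-N)\geq A^n-nA^{n-1}\cdot N$.
\item[(3)] {\rm(Fujita approximation, \cite[Section 11.4]{Laz})} If $L\in N^1(X)$ is big and $\varepsilon>0$, there are a birational morphism $\pi:\widetilde X\to X$ from a projective manifold and a rational ample class $A$ on $\widetilde X$ such that $\pi^*L-A$ is pseudo-effective and $A^n\geq\vol(L)-\varepsilon$.
\end{itemize}
\end{lemma}

\begin{lemma}[Mehta-Ramanathan \cite{MR}, Flenner \cite{Fle}]\label{lem-restriction}
Let $E$ be a torsion-free sheaf on a normal complex projective variety of dimension $n$, and let $A$ be a rational ample class. For large divisible $m$, a general complete intersection curve $C$ of $n-1$ very ample divisors of class $mA$ lies in the smooth locus, $E|_C$ is locally free, and
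$$\mumin(E|_C)=m^{n-1}\min_Q\frac{c_1(Q)\cdot A^{n-1}}{\rk Q},$$
where $Q$ runs over the quotients of $E$.
\end{lemma}

We also recall two facts about vector bundles on complex curves. A finite pull-back of degree $N$ multiplies $\mumin$ by $N$, and a bundle is ample if and only if $\mumin>0$ \cite{Har}.

\section{Weighted BC curvature and slopes along curves}\label{section-slopes}

The goal of this section is the following statement.

\begin{theorem}\label{thm-slope}
Under the assumptions of Theorem \ref{main-weighted}, for every $0<t<\kappa$ there is a nonconstant morphism $f:C\to X$ from a smooth projective curve such that
$$\mumin(f^*T_X)\geq\frac t{2\pi}\int_Cf^*\w.$$
\end{theorem}

\subsection{The Hermitian ratio of several quotients}

\begin{proposition}\label{prop-ratio}
Under the assumptions of Theorem \ref{main-weighted}, let $Q_1,\dots,Q_s$ be quotients of $T_X$ of ranks $p_1,\dots,p_s$, and let $b_j>0$ satisfy $\sum b_jp_j=1$. Then for $t<\kappa$ the class
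$$t[\w]-2\pi\sum_jb_jc_1(Q_j)$$
is not pseudo-effective.
\end{proposition}

\begin{proof}
Choose smooth metrics on the line bundles $\det Q_j$, with curvature forms $\Theta_j$. The natural map $\Lambda^{p_j}T_X\to\det Q_j$ is a nonzero holomorphic section $\eta_j$ of $\Omega_X^{p_j}\otimes\det Q_j$. It is decomposable where $Q_j$ is locally free. Since the decomposable forms make up a closed cone, it is decomposable everywhere.

Let $x$ be a point with $\eta_j(x)\neq0$. Then $\eta_j(x)$ is a multiple of $e^1\wedge\dots\wedge e^{p_j}$ for some $h$-unitary coframe. Let $P_j$ be the orthogonal projection of $T_{X,x}$ onto the span of the dual vectors $e_1,\dots,e_{p_j}$. Inequality \eqref{equa-Bochner} becomes
\begin{equation}\label{equa-eta}
\big(\ddb\log|\eta_j|^2\big)(v,\bar v)\geq\tr\big(P_jR^h(v,\bar v)\big)-\Theta_j(v,\bar v).
\end{equation}

Suppose that the class is pseudo-effective. Then there is a quasi-plurisubharmonic function $\varphi\not\equiv-\infty$ with
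$$t\w-\sum b_j\Theta_j+\ddb\varphi\geq0.$$
Define the Hermitian ratio
$$\psi=e^{\varphi}\prod_j|\eta_j|^{2b_j}.$$
It is upper semicontinuous and not identically zero, so it attains a positive maximum at some point $x$. There $\varphi(x)>-\infty$ and every $\eta_j(x)$ is nonzero. The endomorphism $\Lambda=\sum b_jP_j$ of $T_{X,x}$ is semi-positive of trace one. Hence there is an $\w$-unit vector $v$ with $\tr(\Lambda R^h(v,\bar v))\geq\kappa$.

Near $x$, write $t\w-\sum b_j\Theta_j=\ddb\rho$ with $\rho$ smooth. Then
$$\log\psi=(\varphi+\rho)+w,\qquad w=\sum b_j\log|\eta_j|^2-\rho.$$
The first summand is plurisubharmonic and finite at $x$, and $w$ is smooth near $x$. By \eqref{equa-eta},
$$(\ddb w)(v,\bar v)\geq\tr\big(\Lambda R^h(v,\bar v)\big)-t\geq\kappa-t>0.$$
Consider a holomorphic disc centred at $x$ and tangent to $v$. The mean of $\log\psi$ over a small circle in this disc is strictly larger than $\log\psi(x)$. This contradicts the choice of $x$.
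\end{proof}

\subsection{From a linear form to a curve}
Proposition \ref{prop-ratio} will give a linear form on $N^1(X)$ for which all slopes of $T_X$ are large. This form need not be a complete intersection class on $X$, so we look for the curve on a blow-up. The difficulty is that the determinant of a quotient drops by an exceptional divisor there, and the loss has to be small for all quotients at once. Estimate \eqref{equa-lower} below provides this uniformity.

\begin{proposition}\label{prop-curve}
Let $E$ be a vector bundle on a projective manifold $X$, and let $\theta\in N^1(X)$ be ample. Let $\beta$ be a linear form on $N^1(X)$ which is positive on $\Psef(X)\setminus\{0\}$ and satisfies
$$\beta(c_1(Q))\geq\rk Q\cdot\beta(\theta)$$
for all quotients $Q$ of $E$. Then for every $0<c<1$ there is a nonconstant morphism $f:C\to X$ from a smooth projective curve with $\mumin(f^*E)\geq c\deg f^*\theta$.
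\end{proposition}

\begin{proof}
If $n=\dim X=1$, take $C=X$. So assume that $n\geq2$.

{\em Step 1: choice of a big class.} The slice $\mathcal S=\{D\in\Psef(X):\beta(D)=1\}$ is compact. Let $L$ maximize $\vol$ on it. Then $L$ is big, and by Lemma \ref{lem-volume} (1) the differential of $\vol$ at $L$ exists and vanishes on $\ker\beta$. By homogeneity it is a positive multiple of $\beta$. After rescaling $\beta$, and $\mathcal S$ with it, we may assume that this differential is $n\beta$.

Fix $0<\varepsilon<1/2$. Choose $s>0$ so small that
\begin{equation}\label{equa-derivative}
|\vol(L\pm sD)-\vol(L)\mp ns|\leq ns\varepsilon\qquad\text{for all }D\in\mathcal S.
\end{equation}
Then choose $\pi:\widetilde X\to X$ and $A$ as in Lemma \ref{lem-volume} (3), with $A^n\geq\vol(L)-ns\varepsilon$.

{\em Step 2: comparison of $A^{n-1}$ with $\beta$.} If $D\in\mathcal S$ is nef, then
$$\vol(L+sD)\geq(A+s\pi^*D)^n\geq A^n+nsA^{n-1}\cdot\pi^*D.$$
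By \eqref{equa-derivative} and homogeneity,
\begin{equation}\label{equa-upper}
A^{n-1}\cdot\pi^*D\leq(1+2\varepsilon)\beta(D)\qquad\text{for all nef }D\in N^1(X).
\end{equation}

Next, let $\rho:\widehat X\to\widetilde X$ be any birational morphism from a projective manifold, and let $N$ be any nef class on $\widehat X$. We claim that
\begin{equation}\label{equa-lower}
A^{n-1}\cdot\rho_*N\geq(1-2\varepsilon)\,\beta(\pi_*\rho_*N).
\end{equation}
The class $D=\pi_*\rho_*N$ is pseudo-effective. The claim is clear if $D=0$, so we may rescale and assume that $D\in\mathcal S$. The difference between $L-sD$ and the push-forward of $\rho^*A-sN$ is $\pi_*(\pi^*L-A)$, which is pseudo-effective. So Lemma \ref{lem-volume} (2) gives
$$\vol(L-sD)\geq\vol(\rho^*A-sN)\geq A^n-nsA^{n-1}\cdot\rho_*N.$$
The left-hand side is at most $\vol(L)-ns+ns\varepsilon$ by \eqref{equa-derivative}, and \eqref{equa-lower} follows.

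{\em Step 3: slopes on $\widetilde X$.} Fix an ample divisor $H$ on $X$, independent of $\varepsilon$, such that $E\otimes\mathcal O(H)$ is globally generated. Let $\widetilde Q$ be a quotient of $\pi^*E$ of rank $r$. It agrees with a quotient $Q$ of $E$ on the open set where $\pi$ is an isomorphism. Choose $\rho$ so that $\widehat Q=\rho^*\widetilde Q/\mathrm{torsion}$ is locally free. The twist of $\widehat Q$ by the pull-back of $H$ is globally generated, so $N=c_1(\widehat Q)+r\rho^*\pi^*H$ is nef. Moreover,
$$\rho_*N=c_1(\widetilde Q)+r\pi^*H,\qquad\pi_*\rho_*N=c_1(Q)+rH.$$
By \eqref{equa-lower}, \eqref{equa-upper} and the hypothesis on $\beta$,
\begin{align*}
\frac{c_1(\widetilde Q)\cdot A^{n-1}}r&\geq(1-2\varepsilon)\big(\beta(\theta)+\beta(H)\big)-(1+2\varepsilon)\beta(H)\\
&=(1-2\varepsilon)\beta(\theta)-4\varepsilon\beta(H).
\end{align*}
Also $0<A^{n-1}\cdot\pi^*\theta\leq(1+2\varepsilon)\beta(\theta)$. If $\varepsilon$ was chosen small enough, every quotient of $\pi^*E$ therefore has slope at least $c\,A^{n-1}\cdot\pi^*\theta$. We take for $C\subset\widetilde X$ the curve of Lemma \ref{lem-restriction}, and $f=\pi|_C$.
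\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-slope}]
Choose $t<t_1<t_2<\kappa$. By Lemma \ref{lem-projective}, $X$ is projective and $\theta_i=t_i[\w]/2\pi$ is an ample class in $N^1(X)$. Let $\mathcal C$ be the convex hull of the classes
$$\frac{c_1(Q)}{\rk Q}-\theta_2,$$
where $Q$ runs over all quotients of $T_X$. Proposition \ref{prop-ratio} says that $\mathcal C$ is disjoint from the cone $-\Psef(X)$. Hence there is a nonzero linear form $\beta_0$ which is non-negative both on $\mathcal C$ and on $\Psef(X)$. Since $\theta_2-\theta_1$ is interior to $\Psef(X)$, we have $\beta_0(\theta_2-\theta_1)>0$.

Let $H$ be ample with $T_X\otimes\mathcal O(H)$ globally generated, and put $\beta(D)=\beta_0(D)+\delta\,D\cdot H^{n-1}$ with $\delta>0$. Then $\beta$ is positive on $\Psef(X)\setminus\{0\}$. Each class $c_1(Q)+\rk Q\cdot H$ is effective, so
$$\frac{\beta(c_1(Q))}{\rk Q}-\beta(\theta_1)\geq\beta_0(\theta_2-\theta_1)-\delta\,(H+\theta_1)\cdot H^{n-1}.$$
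The right-hand side does not depend on $Q$ and is positive for small $\delta$. Now apply Proposition \ref{prop-curve} with $E=T_X$, $\theta=\theta_1$ and $c=t/t_1$.
\end{proof}

\section{Interpolation by rational curves}\label{section-interpolation}

Definition \ref{defn-interpolating} makes sense over any algebraically closed field. We first extract many interpolating curves from one very flexible curve, then use positive characteristic to obtain such a curve, and finally deduce the geometric statements.

\subsection{Colliding marked points}

\begin{proposition}\label{prop-collide}
Let $X$ be an irreducible projective variety over an algebraically closed field, with an ample divisor $H$. Let $f:C\to X_{\mathrm{reg}}$ be a morphism from a smooth projective curve, and let $l\geq1$. Assume that
$$H^1\big(C,f^*T_X(-D)\big)=0$$
for every effective divisor $D$ of degree $kl$. Then every $k$-point datum on $X$ has an interpolating curve of $H$-degree at most $(\deg f^*H)/l$.
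\end{proposition}

\begin{proof}
Let $(a_i,x_i)$ be the datum. We may assume that all $a_i$ lie in $\mathbb A^1$. Put $d=\deg f^*H$.

{\em Step 1: the moving points.} Choose distinct points $q_1,\dots,q_l\in C$ and a rational function $z$ on $C$ with a simple zero at each $q_j$. Since $z$ is \'etale at these points, there are a smooth irreducible pointed curve $(T,0)$, a regular function $t$ on $T$ vanishing only at $0$, and morphisms $p_{ji}:T\to C$ such that
$$p_{ji}(0)=q_j,\qquad z\circ p_{ji}=a_i\,t\qquad(1\leq j\leq l,\ 1\leq i\leq k).$$
After shrinking $T$, the $kl$ points $p_{ji}(\tau)$ are distinct for every $\tau\in T^*=T\setminus\{0\}$.

By the vanishing assumption, $\Hom(C,X_{\mathrm{reg}})$ is smooth at $[f]$, and evaluation at any $kl$ distinct points is a smooth morphism to $X^{kl}$ near $[f]$ (see \cite[Sections II.1 and II.3]{Kol}). Let $M$ be the irreducible component through $[f]$. It follows that
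$$M\times T^*\to X^{kl}\times T,\qquad(g,\tau)\mapsto\big((g(p_{ji}(\tau)))_{j,i},\tau\big)$$
is dominant. So its image contains a dense open set $U\subset X^{kl}\times T^*$.

Let $\mathbf x\in X^{kl}$ be the point whose $(j,i)$ entry is $x_i$. Take an irreducible curve in $X^{kl}\times T$ which passes through $(\mathbf x,0)$ and meets $U$. After a finite cover, its generic point lifts to $M\times T^*$. We obtain a smooth pointed curve $(\Delta,0)$, a nonconstant pointed morphism $\Delta\to T$, and a family $g_\delta\in M$ for $\delta\in\Delta\setminus\{0\}$, with the following property:
\begin{equation}\label{equa-limit}
\text{the map }\delta\mapsto g_\delta(p_{ji}(\delta))\text{ extends to }\Delta\text{ and takes the value }x_i\text{ at }0.
\end{equation}
Here we keep the names $t$ and $p_{ji}$ for the pull-backs to $\Delta$. We shrink $\Delta$ so that $t$ vanishes only at $0$.

{\em Step 2: the limit.} Consider the rational map
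$$G=(w,g):C\times\Delta\dashrightarrow\PP^1\times X,\qquad w=z/t.$$
It is a morphism away from $C\times\{0\}$. Resolve it by successively blowing up points over $0$, and call the resulting smooth surface $S$. Let $S_0=\sum m_EE$ be the fibre of $S$ over $0$.

The function $w$ is indeterminate at $(q_j,0)$. Hence the preimage $B_j\subset S$ of this point is a connected union of smooth rational curves. The curves $B_1,\dots,B_l$ are pairwise disjoint. We claim that $\Gamma_j=G(B_j)$ is an interpolating curve for each $j$.

The section $p_{ji}$ lifts to a section of $S\to\Delta$, which meets $B_j$. Along it $w$ is constantly equal to $a_i$. So by \eqref{equa-limit}, $\Gamma_j$ contains $(a_i,x_i)$ for every $i$.

For general $c\in\mathbb A^1$, the divisor $w^{-1}(c)$ contains no component of $S_0$. Near $B_j$ it is therefore the strict transform of $\{z=ct\}$, which meets $C\times\{0\}$ transversally at $(q_j,0)$. It is disjoint from the strict transform of $C\times\{0\}$, on which $w=\infty$. The projection formula now gives
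$$\sum_{E\subset B_j}m_E\deg(w|_E)=1.$$
Thus $w$ maps exactly one component of $B_j$ isomorphically onto $\PP^1$, and is constant on all the others. The image of that component is a graph. The other images are points or rational curves in fibres of $\PP^1\times X\to\PP^1$. Since $\Gamma_j$ is connected, the claim follows.

Finally, $g^*H$ has degree $d$ on every fibre of $S\to\Delta$, and non-negative degree on each component of $S_0$. Hence $\sum_jH\cdot\Gamma_j\leq d$, and some $\Gamma_j$ has degree at most $d/l$.
\end{proof}

\subsection{Proof of Theorem \ref{main-break}}

\begin{proof}[\bf Proof of Theorem \ref{main-break}]
Fix a $k$-point datum. Put $d=\deg f^*H$, $\mu=\mumin(f^*T_X)$ and $N=\lfloor kd/\mu\rfloor$. Choose a rational number $0<\nu<\mu$ with $kd/\nu<N+1$. Replacing $C$ by a finite cover multiplies $d$, $\mu$ and $\nu$ by the same factor, so we may assume that $\nu$ is an integer. Let $\mathcal L$ be a line bundle of degree $\nu$ on $C$. Then $f^*T_X\otimes\mathcal L^{-1}$ is ample. Let $\gamma$ be the genus of $C$.

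Spread out $X$, $H$, $C$, $f$, $\mathcal L$ and the datum over a finitely generated subring $\mathcal A\subset\C$. After localizing $\mathcal A$, all the stated properties hold on every geometric fibre. In particular, $X$ is irreducible, the $a_i$ are distinct, $f$ maps into the smooth locus, and $f^*T_X\otimes\mathcal L^{-1}$ is ample.

Consider the geometric fibre over a closed point, of characteristic $p$. Let $f_e:C_e\to X$ be the composition of $f$ with the $e$-th iterate of the linear Frobenius morphism. The curve $C_e$ still has genus $\gamma$, and $\deg f_e^*H=p^ed$. Ampleness is preserved by finite pull-back, so every line bundle quotient of $f_e^*T_X$ has degree greater than $p^e\nu$. Put
$$l=\left\lfloor\frac{p^e\nu-2\gamma}k\right\rfloor,$$
which is positive for large $e$, and let $D$ be an effective divisor of degree $kl$ on $C_e$. If $H^1(C_e,f_e^*T_X(-D))$ were nonzero, Serre duality would give a nonzero map $f_e^*T_X\to K_{C_e}(D)$. Its image would be a line bundle quotient of degree at most $2\gamma-2+kl<p^e\nu$, a contradiction.

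By Proposition \ref{prop-collide}, the reduced datum has an interpolating curve of degree at most $p^ed/l$. This number tends to $kd/\nu<N+1$ as $e\to\infty$. Degrees are integers, so there is an interpolating curve of degree at most $N$.

It remains to return to characteristic zero. An interpolating curve of degree at most $N$ is described by at most $N+1$ morphisms $\PP^1\to X$ whose degrees have sum at most $N$, by the fibres of $\PP^1\times X$ that contain the vertical components, and by incidence conditions of one of finitely many combinatorial types. Such data are parametrized by a scheme of finite type over $\Spec\mathcal A$. Its image is constructible and contains every closed point, hence also the generic point. So an interpolating curve of degree at most $N$ exists over $\C$.
\end{proof}

\subsection{Proofs of the area bounds and applications}

\begin{proof}[\bf Proof of Theorem \ref{main-weighted} and Theorem \ref{main-area}]
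Fix a datum and $0<t<\kappa$, and let $f$ be given by Theorem \ref{thm-slope}. By Lemma \ref{lem-projective}, there are rational ample classes $H_m$ converging to $[\w]$. Theorem \ref{main-break} is homogeneous in $H$, so it gives interpolating curves $\Gamma_m$ with
$$H_m\cdot\Gamma_m\leq k\,\frac{\deg f^*H_m}{\mumin(f^*T_X)}.$$
Effective $1$-cycles of bounded degree on $X$ represent only finitely many numerical classes. Hence one class occurs for infinitely many $m$. Passing to the limit, we find an interpolating curve of area at most $2\pi k/t$. The same finiteness allows us to let $t$ tend to $\kappa$. This proves Theorem \ref{main-weighted}, and Theorem \ref{main-area} follows from Lemma \ref{lem-curvature} (1).
\end{proof}

For $k=2$, the projection of $\Gamma$ to $X$ is a connected union of rational curves containing $x_1$ and $x_2$, or a point. Its area is at most that of $\Gamma$. This gives Corollary \ref{coro-two}.

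\begin{proof}[\bf Proof of Theorem \ref{main-sharp}]
Fix distinct points $a_1,\dots,a_k$, and take general points $x_1,\dots,x_k\in\PP^n$. Let $\Gamma$ be an interpolating curve of degree $d$, whose graph component has degree $d_0$. Let $m$ be the number of points $(a_i,x_i)$ not on this graph. Each of them lies on its own vertical component, so $d\geq d_0+m$. The morphisms $\PP^1\to\PP^n$ of degree $d_0$ form a variety of dimension $(n+1)d_0+n$. As the $x_i$ are general, we must have $(n+1)d_0+n\geq n(k-m)$. Therefore
\begin{equation}\label{equa-count}
(n+1)d\geq n(k-1).
\end{equation}
If $k=(n+1)j$, this forces $d\geq nj$. So the area is at least $2\pi nj=2\pi kn/(n+1)$, which proves (1).

For (2), take general points of $(\PP^1)^n$. An interpolating curve projects to an interpolating curve for each factor. By \eqref{equa-count} for $\PP^1$, its degree on each factor is at least $k/2$ when $k$ is even. Each factor has area $4\pi/(n+1)$, so the total area is at least $2\pi kn/(n+1)$.

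For (3), suppose that $\hsc\not\equiv2$. By Lemma \ref{lem-curvature} (2) and Theorem \ref{main-weighted}, every datum then has an interpolating curve of area at most $2\pi k/\kappa<2\pi kn/(n+1)$. So equality can be attained only if $\hsc\equiv2$. In that case $X$ is a simply connected complex space form \cite{Tsu}, hence $\PP^n$ with the Fubini-Study metric.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{coro-Fano}]
In case (1), Lemma \ref{lem-restriction} provides a curve $C\subset X_{\mathrm{reg}}$ with $\mumin(T_X|_C)=-K_X\cdot C/n$. We apply Theorem \ref{main-break} to an ample Cartier multiple of $-K_X$.

In case (2), let $Q$ be a quotient of $T_X$ of rank $p$, and write $\det Q=\mathcal O(aH)$. Then $H^0(X,\Omega_X^p\otimes\mathcal O(aH))\neq0$. If $p=n$, then $a>0$ because $X$ is Fano. If $p<n$, the Akizuki-Nakano theorem excludes $a<0$, and $H^{p,0}(X)=0$ excludes $a=0$. So $a\geq1$ in all cases. Lemma \ref{lem-restriction} now provides a curve with $\mumin(T_X|_C)\geq H\cdot C/n$, and Theorem \ref{main-break} applies.
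\end{proof}

\begin{remark}
Under $\hsc\geq2$, the example of $\PP^n$ shows that the bound in Corollary \ref{coro-two} cannot be lowered below $2\pi$. The value $2\pi$ is also the least area needed to join two general points in any product of projective spaces with Fubini-Study metrics and $\min\hsc=2$. We do not know whether $2\pi$ always suffices. The constant $2\pi k/\kappa$ in Theorem \ref{main-weighted} is already optimal for $k=2$, by Theorem \ref{main-sharp} (2), so a proof would need more than the weighted BC curvature bound.
\end{remark}

\end{document}
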